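# Volume-preserving diffeomorphisms for which Pinsker's conjecture fails

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pinsker conjectured that every ergodic transformation is the product of a K-automorphism and a transformation of zero entropy. Ornstein disproved this by cutting and stacking, whereas Pesin theory shows that it holds for smooth area-preserving surface diffeomorphisms. We show that it fails for a $C^\infty$ volume-preserving diffeomorphism in dimension three, the lowest possible dimension. We also give a weakly mixing smooth counterexample, and a smooth K-diffeomorphism with no measurable square root. The examples come from a map whose first return map is a three-dimensional baker map with countably many branches.

## 1. Introduction

A chaotic system may have observables whose future is determined by their past, and others that keep producing information. One would like to separate the two kinds completely, into a deterministic system and a purely random one running independently. Pinsker [15] conjectured that this is always possible.

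Ornstein [13] found a K-automorphism with no square root and deduced that the conjecture is false. He then gave a mixing counterexample. Rudolph [17] constructed non-isomorphic K-automorphisms with isomorphic squares. A weaker splitting always exists, by a theorem of Austin [3].

These counterexamples are abstract, and an abstract system of finite entropy need not have a smooth volume-preserving model [12]. On surfaces, smoothness makes the conjecture true. By Pesin [14], an ergodic $C^2$ area-preserving surface diffeomorphism of positive entropy is the product of a Bernoulli shift and a finite rotation.

In higher dimensions, smooth K-diffeomorphisms that are not Bernoulli were constructed by Katok [10] and, in dimension four, by Kanigowski, Rodriguez Hertz and Vinhage [8]. Gerber and Kunde [6] showed that K-diffeomorphisms of $\mathbb T^5$ cannot be classified. Being K, all these maps satisfy Pinsker's conjecture. We know of no earlier smooth volume-preserving counterexample in any dimension. This paper provides such counterexamples.

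### 1.1. Splitting

An **automorphism** is an invertible measure-preserving map of a standard probability space. Its **Pinsker algebra** is its largest factor of zero entropy, and it is **K** if this factor is trivial. We say it **splits** if it is isomorphic to the product of a K-automorphism and an automorphism of zero entropy. A **volume** is a probability measure with a positive smooth density.

**Theorem 1.1.** *There is an ergodic $C^\infty$ volume-preserving diffeomorphism of a closed connected three-manifold that does not split.*

This example has a factor of period two. In a higher dimension we can remove all eigenfunctions.

**Theorem 1.2 (Weak mixing).** *There is a weakly mixing $C^\infty$ volume-preserving diffeomorphism of a closed connected seven-manifold that does not split.*

We do not obtain a mixing example. Both theorems use the following map.

**Theorem 1.3 (No square root).** *There are a $C^\infty$ volume-preserving diffeomorphism $f$ of $\mathbb T^3$ and a smooth volume-preserving involution $\iota$ commuting with it such that:*

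1. *$f$ and $\iota f$ are K, have the same square, and are not isomorphic;*
2. *$\iota f$ is not the square of any automorphism.*

### 1.2. Baker maps and bricks

Our first return map resembles the hetero-chaos baker map of Saiki, Takahasi and Yorke [18], whose language of bricks we borrow. That map has an expanding direction, a contracting direction, and a third direction governed by a biased integer-valued sum along the itinerary. To deal with the lack of uniform hyperbolicity, they cut trajectories at well-chosen times. This gives *bricks*: boxes that have full stable length at the start and full unstable size at the end. Their two-bricks lemma joins any two bricks.

In our map the biased sum translates the third coordinate $z$, and hyperbolicity fails because trajectories linger near some fixed points. We cut trajectories between these episodes and prove a two-bricks lemma with areas (Prop. 3.2). Its constant does not depend on how long the episodes last. The K property, our averaging estimate and our rigidity result all rest on this uniformity.

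### 1.3. Clocks

The coordinate $z$ moves by multiples of an irrational number $\alpha$ with convergents $p_k/q_k$. Thus $q_kz \bmod 1$ is a slowly turning **clock**. We insert regions of nearly stagnant motion so that the speed of clock $k$ records the positions of clocks $k+1$ and $k+2$, up to turning both by one half. We then show that an automorphism commuting with $f^2$ either preserves all sufficiently slow clocks or turns them all by one half.

Several ingredients come from elsewhere. The slow-down at fixed points is Katok's [9]. Singular return times over a rotation go back to Kochergin [11]. Distinguishing patterns by their rates of repetition is an idea of Feldman [5], and obtaining rigidity from finite codes is Ornstein's [13].

We construct $f$ in Sec. 2, study bricks in Sec. 3 and clocks in Sec. 4, and prove the theorems in Sec. 5. We write $\mathbb T=\mathbb R/\mathbb Z$. Constants $C$ do not depend on $k$, on $z$, or on the parameters $t_k$ introduced below.

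## 2. Constructing the map

In Sec. 2.1 we define a surface map and a cocycle with nonzero mean. In Sec. 2.2 we design the stagnant regions, and in Sec. 2.3 we assemble $f$.

### 2.1. A surface map with drift

Let $e_0=(0,0)$, $e_1=(\frac12,0)$, $e_2=(0,\frac12)$ and $e_3=(\frac12,\frac12)$. The quotient of $\mathbb T^2\setminus\{e_1,e_2\}$ by $x\mapsto-x$ is an open annulus. Let $\Theta\colon\mathbb T^2\setminus\{e_1,e_2\}\to\mathbb T$ be the pull-back of its angular coordinate.

A matrix $B\in SL(2,\mathbb Z)$ congruent to $I$ mod 2 fixes each $e_i$, and preserves the orientation and both ends of the annulus. Hence $\Theta\circ B-\Theta$ has a continuous real lift. Let $\operatorname{wind}(B)$ be the value of this lift at $e_3$ minus its value at $e_0$. This is a homomorphism with $\operatorname{wind}(-I)=0$. It equals the degree of $\Theta$ on the loop $B\gamma-\gamma$, where $\gamma$ is the segment from $e_0$ to $e_3$.

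For $B_1=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and its transpose $B_2$, this loop is homotopic to a circle that projects to a core curve of the annulus. So $\operatorname{wind}(B_i)=\pm1$. One of $B_1^2B_2$ and $-B_1^2B_2^{-1}$, whose traces are 10 and 6, therefore has $\operatorname{wind}=\pm1$. Call it $A$, and let $\Lambda=e^\lambda>1$ be its larger eigenvalue.

Near each $e_i$ we use eigencoordinates $(x_1,x_2)$, and put $r=(x_1^2+x_2^2)^{1/2}$ and $D=r\partial_r$. After a homotopy, $\Theta$ is smooth, vanishes near $e_0,e_3$, and is a multiple of the polar angle near $e_1,e_2$.

Fix a Markov partition into small rectangles $P_a$ such that each $e_i$ is a common corner of four of them. One obtains it by refining the partition of [1] by its images under $x\mapsto\pm A^nx+e_i$, for a long finite range of $n$. We call these sixteen rectangles **neutral**. Let $r_0$ be very small compared with the rectangles and with the neighborhoods above.

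Put $\ell=\sqrt{\log(1/r)}$ and $R=e^{-\ell}$. For a small $r_1<r_0$, choose a smooth nonincreasing function $\rho_0(r)$ with
$$\rho_0=1\quad(r\ge r_0),\qquad \rho_0=\frac{R^2}{2\ell r^2}\quad(r\le r_1).$$
For $r\le r_1$ we have
$$\rho_0\,r\,dr=R\,dR,\qquad DR=\frac R{2\ell},\qquad D\log\rho_0=-2+O(1/\ell),\qquad |D^2\rho_0|\le C\rho_0.\tag{2.1}$$

Let $g$ be the time-one map of $V_0=\lambda\rho_0^{-1}(x_1,-x_2)$ on the four discs $r<\Lambda r_0$, and let $g=A$ elsewhere. Let $\Sigma$ be the torus with the smooth structure in which $R$ replaces $r$ as polar radius near each $e_i$. By (2.1), $\rho_0\,dx$ is a smooth area on $\Sigma$. We scale $dx$ so that this area has total mass one.

The Hamiltonian of $V_0$ is a multiple of $x_1x_2$. Since $r=\exp(-\log^2R)$, it is **flat** at $R=0$, meaning that all its derivatives vanish there. So $g$ is a smooth area-preserving diffeomorphism of $\Sigma$.

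Let $\tilde c$ be a real lift of $\Theta\circ g-\Theta$. It is smooth on $\Sigma$ because $d\Theta(V_0)$ is flat. Near $e_0$ and $e_3$ it takes constant integer values that differ by one. At one of these two points, which we call $p$, the value differs from the mean of $\tilde c$. Subtracting an integer, we arrange that
$$\tilde c=0\text{ near }p,\qquad \Phi:=\int\tilde c\,\rho_0\,dx\ne0 .$$

### 2.2. Traps

Let $\alpha$ have partial quotients $a_1=1$ and $a_{k+1}=2\lceil q_k^{1/\sqrt k}\rceil$. Every $q_k$ is odd. Put
$$\theta_k=q_k\alpha-p_k,\quad Q_k=\frac{q_{k+1}}{q_k},\quad s_k=k^{-3},\quad \varepsilon_k=(q_kq_{k+1})^{-1/2},\quad n_k=k^{60}q_{k+1}.$$
Then $\frac12\le q_{k+1}|\theta_k|\le1$, $Q_k=q_k^{o(1)}$, and $\log Q_k\ge e^{\sqrt k}/\sqrt k$ for large $k$.

A sequence is **moderate** if it is $O(\exp(\log^Ck))$ for some $C$. It is **negligible** if it is $O(e^{-m_k})$ for every moderate sequence $m_k$. Any fixed negative power of $Q_{k-1}$, $Q_k$ or $Q_{k+1}$ is negligible. From now on $k\ge k_0$, with $k_0$ large.

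The **reading** of clock $k$ is
$$d_k(z)=\lfloor 2k^6q_kz\rfloor\in\mathbb Z/2k^6\mathbb Z.$$
Its **type** is the integer
$$\tau_k(z)=\pm\Big(1+\big(d_{k+1}\bmod (k+1)^6\big)+(k+1)^6\big(d_{k+2}\bmod(k+2)^6\big)\Big),$$
with the plus sign exactly when $q_{k+1}z$ and $q_{k+2}z$ lie in the same half of $[0,1)$. The type determines the pair $(d_{k+1},d_{k+2})$ up to turning both clocks by one half. Turning just one of them changes its sign.

Regard $k^{-13}\tau_k$ as a step function of $(q_{k+1}z,q_{k+2}z)\in\mathbb T^2$. Multiply it, in each variable, by a smooth cutoff that is the same on every cell, vanishes near the ends of the cell, and equals one at relative distance at least $e^{-k}$ from them. The result $W_k$ has mean zero in each variable. We choose the cutoffs so that its derivatives of order $j$ are at most $C_je^{2kj}$. Let $\widehat W_k$ be its integral from $0$ in the second variable.

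Fix a smooth even function $\chi$, nonincreasing on $[0,\infty)$, equal to one on $[0,\frac34]$ and supported in $(-1,1)$. For a parameter $t_k\in[\frac12,1]$, define
$$\Xi_k(y')=\frac{t_k\,\chi(y')\,\widehat W_k(q_{k+1}z,q_{k+2}z)}{s_k\varepsilon_kq_{k+2}},\qquad z=\frac1k+s_k\varepsilon_ky'.$$
Then
$$\Xi_k'=t_k\chi W_k+\text{a negligible error},\qquad |\Xi_k^{(j)}|\le C_je^{2kj}(\varepsilon_kq_{k+2})^{j-1}\quad(j\ge1).\tag{2.2}$$
In particular $|\Xi_k'|\le\frac12$.

Let $E$ be a smooth convex function that vanishes on $(-\infty,0]$, has $E'(y)=\exp(-\log^2y)$ for small $y>0$, and has $E'=\frac12$ on $[1,\infty)$. For $u\ge0$ put
$$\xi^*(u,y)=E(u-2+y)-E(u-2-y),\qquad \xi^0=y+\chi(u/4)\chi(y/4)(\xi^*-y).$$
The function $\xi^*$ lies between $0$ and $y$. It follows that $\xi^0$ vanishes on the triangle $\Omega=\{u+|y|\le2\}$ and that $\partial_y\xi^0>0$ outside it.

Define $\xi_k=(1-\varepsilon_k)\xi^0+\varepsilon_ky$, except on $[0,1]\times[-1,1]\subset\Omega$, where we put
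$$\xi_k(u,y)=\varepsilon_ky'\quad\text{when}\quad y=y'+\chi(u)\Xi_k(y').$$
This is a smooth function, equal to $y$ outside the box $[0,4]\times[-4,4]$. Write $w=\partial_y\xi_k$, and let $\partial$ denote differentiation with respect to $u$ along the level curves of $\xi_k$.

**Lemma 2.1.** *The following hold on the box.*

1. *Each partial derivative of $\xi_k$ is bounded uniformly in $k$.*
2. *$Cw\ge\max(\varepsilon_k,|\xi_k|)$.*
3. *$\partial w\ge-Cw$, $(\partial w)^2\le Cw$ and $|\partial^2w|\le C$.*
4. *For small $\delta>0$, we have $C\min(w,|\xi_k|)\ge\delta\exp(-\log^2\delta)$ outside the union of $\Omega$ and a set of area $C\delta$.*

*Proof.* By (2.2), each fixed derivative of $y'(u,y)$ is at most $q_k^{o(1)}$, while $\varepsilon_k\le1/q_k$. This gives (1).

On $[0,1]\times[-1,1]$ we have $w=\varepsilon_k/(1+\chi(u)\Xi_k'(y'))$, and $y'$ is constant on level curves. This gives (2) and (3) there. Outside $[0,3]\times[-3,3]$ we have $Cw\ge1$ and $C|\xi_k|\ge|y|$, which suffices for (2)–(4).

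In the remaining region put $\tilde E(y)=(1-\varepsilon_k)E(y)+\varepsilon_ky/2$. Then $\xi_k=\int_{u-2-y}^{u-2+y}\tilde E'$ and $w=w_++w_-$, where $w_\pm=\tilde E'(u-2\pm y)$. Monotonicity of $\tilde E'$ gives (2). It also gives (4) where $|y|\ge\delta$ and $u+|y|\ge2+2\delta$.

Along a level curve, $\partial(u\pm y)=2w_\mp/w$. Since $E'\ge0$ has bounded second derivative, $(E'')^2\le CE'$. Hence
$$0\le\partial w_\pm=2\tilde E''(u-2\pm y)\,w_\mp/w\le C\sqrt w .$$
Therefore $|\partial(w_\mp/w)|\le C/\sqrt w$, and $|\partial^2w_\pm|\le C$. ∎

### 2.3. The map $f$

Let $M=\Sigma\times\mathbb T$, with coordinates $(x,Z)$, volume $\mu=\rho_0\,dx\,dZ$ and involution $\iota(x,Z)=(x,Z+\frac12)$.

Near $\{p\}\times\mathbb T$ put $u=R/s_k$ and $y=(Z-1/k)/s_k$. The box $\{u\le4,\ |y|\le4\}$ and its image under $\iota$ form the $k$-th **trap**. Different traps are disjoint. Define $\zeta\colon M\to\mathbb T$ by $\zeta=1/k+s_k\xi_k(u,y)$ on this box, by $\zeta\circ\iota=\zeta+\frac12$ on its image, and by $\zeta=Z$ outside the traps.

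Let $\Omega_k\subset M$ be the union of the two sets corresponding to $\Omega$. The set $I_k=\zeta(\Omega_k)$ consists of two intervals of length $4s_k\varepsilon_k$.

Near $\{p\}\times\mathbb T$, consider the vector field
$$V=\big(\partial_Z\zeta\cdot V_0,\ -d_x\zeta(V_0)\big).$$
It is divergence-free and preserves $\zeta$. By Lem. 2.1(1), the derivatives of $\zeta$ of order $j$ are $O(R^{-j})$. So $V$ is smooth, and is flat along $\{p\}\times\mathbb T$. Define $f$ to be the time-one map of $V$ over the disc $r<\Lambda r_0$ around $p$, and put
$$f(x,Z)=(g(x),Z+\alpha\tilde c(x))$$
elsewhere. This is a $C^\infty$ diffeomorphism. It preserves $\mu$, commutes with $\iota$, and is infinitely tangent to the identity along $\{p\}\times\mathbb T$.

Choose a real lift $\tilde\Theta$ of $\Theta$ on the interior of each rectangle, vanishing near $p$. Put $z=\zeta-\alpha\tilde\Theta(x)$, and call the level sets of $z$ **layers**. In the measurable coordinates $(x,z)$,
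$$\mu=\rho(x,z)\,dx\,dz,\qquad f(x,z)=(g_z(x),z+\alpha c(x)).$$
Here $\rho=\rho_0/\partial_Z\zeta$, and $g_z$ is defined like $g$ with $\rho(\cdot,z)$ in place of $\rho_0$. The function $c=\tilde c-\tilde\Theta\circ g+\tilde\Theta$ equals an integer $c(a,b)$ on $P_a\cap A^{-1}P_b$. It has mean $\Phi$ and vanishes wherever $\rho\ne\rho_0$. We have $c(a,a)=0$ at $p$, and $c(a,a)=\pm1$ at the other point of $\{e_0,e_3\}$. The parameter $t_k$ affects $\rho(\cdot,z)$ only for $z\in I_k$.

For every $z$, near each $e_i$,
$$\rho=\rho_0\quad(r\ge r_1),\qquad -D\rho\ge\rho,\quad |D^2\rho|\le\rho^2\quad(r\le r_1).\tag{2.3}$$
Indeed, $Du$ and $D^2u$ are $O(1/\ell)$ in a trap. So (2.1) and Lem. 2.1(3) give $D\log\rho\le-2+C/\ell$ and $|D^2\rho|\le C\rho_0/w^2$. These imply (2.3) when $r_1$ is small and $k_0$ is large.

## 3. Bricks, the K property and averaging

We prove the two-bricks lemma in Sec. 3.1. We deduce the K property in Sec. 3.2 and a uniform ergodic theorem in Sec. 3.3.

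### 3.1. Bricks

Put $P_a^*=P_a\setminus AP_a$ if $P_a$ is neutral, and $P_a^*=P_a$ otherwise. Let $Y_0=\bigcup P_a^*$ and $Y=Y_0\times\mathbb T$. On $Y$ we have $\mu=dx\,dz$.

Let $F$ be the first return map to $Y$, and $H$ the return time. The first $H$ points of the trajectory of a point of $Y$ form a **column** of height $H$. Columns cover $M$ up to a null set.

A column lies in one rectangle $P_a$. Its **letter** is $(a,H,b)$, where $P_b$ is the next rectangle visited. Its **label** $c_Y$ is the sum of $c$ over it, which depends only on the letter. For an admissible word $\mathbf w$ of letters with total label $c(\mathbf w)$, the **brick** $[\mathbf w]_z$ is the set of $x\in Y_0$ such that the itinerary of $(x,z)$ begins with $\mathbf w$.

In a neutral rectangle, choose signs so that $x_1,x_2\ge0$, and put $v=x_1x_2$. The slow-down delays the hyperbola with parameter $v$ by
$$\sigma(v)=\int_{\mathbb R}\Big(\rho\big(\sqrt{2v\cosh2\lambda t},z\big)-1\Big)\,dt .$$
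Put $\kappa=-\lambda v\sigma'$.

**Lemma 3.1.** *We have $\kappa\ge0$ and $|v\kappa'|\le C(1+\kappa)^2$.*

*Proof.* The operator $v\partial_v$ acts on the integrand as $D/2$, so $\kappa=\frac\lambda2\int|D\rho|\,dt$. Since $|d\log r/dt|\le\lambda$, this is at least $\rho_{\max}-1$, where $\rho_{\max}$ is the maximum of $\rho$ on the hyperbola. The time spent in $r_1\le r\le r_0$ is bounded. By (2.3),
$$|v\kappa'|\le\tfrac\lambda4\int|D^2\rho|\,dt\le C+\rho_{\max}\,\kappa. \qquad∎$$

**Proposition 3.2 (Two bricks, with areas).** *If $\mathbf w\mathbf w'$ is admissible, then*
$$\big|[\mathbf w\mathbf w']_z\big|\ge C^{-1}\big|[\mathbf w]_z\big|\,\big|[\mathbf w']_{z+\alpha c(\mathbf w)}\big|>0 .$$
*Moreover, $z$ and the two-sided itinerary determine the point.*

*Proof.* Branches of $F$ that start in a non-neutral rectangle are affine, with derivative $A$. A neutral branch of height $n$ is
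$$(x_1',x_2')=(Lx_1,x_2/L),\qquad L=e^{\lambda(n-\sigma(v))}=x_1'x_2/v .$$
We use $(x_1',x_2)$ as coordinates on this branch. They range over a rectangle and are bounded away from zero, and
$$d\log v=\frac{d\log x_1'+d\log x_2}{1+\kappa}.$$
By Lem. 3.1, the functions $\log v$, $\log L$ and $\log(1+\kappa)$ are uniformly Lipschitz in these coordinates. Wherever $\sigma\neq0$, both $v$ and $1/L$ are $O(r_0^2)$. In all cases $L\ge\Lambda$.

A vector of slope $m\in[-1,1]$ is stretched horizontally by a factor $j$ and acquires a slope $m'$, where
$$j=L\Big(1+\kappa+\frac{\kappa mv}{x_2^2}\Big)\ge\Lambda,\qquad m'=\frac{-\kappa v/x_1'^2+L^{-2}(1-\kappa)m}{1+\kappa+\kappa mv/x_2^2}\in[-1,1].$$
Thus $\log j$ and $m'$ are uniformly Lipschitz in $(x_1',x_2,m)$. Since area is preserved, $|\partial m'/\partial m|=j^{-2}\le\Lambda^{-2}$.

Differentiate $x_1=v/x_2$ and $x_2'=v/x_1'$. The derivatives $\partial x_1/\partial x_1'$ and $\partial x_2'/\partial x_2$ are at most $1/\Lambda$, and the other two are $O(r_0^2)$. So if two points of a layer share $n$ letters, their distances $\Delta_i$ in the maximum norm after $i$ returns satisfy
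$$\Delta_i\le\vartheta\max(\Delta_{i-1},\Delta_{i+1})\qquad(0<i<n),$$
with a uniform $\vartheta<1$. Hence $\Delta_i\le C\vartheta^{\min(i,n-i)}$. This proves the last assertion.

It also follows that the differences of slopes, and of $\log j$, along the two trajectories have bounded sums. So the total horizontal stretch on $[\mathbf w]_z$ is within a uniform factor of one number $j_z(\mathbf w)$, for all points and all initial slopes in $[-1,1]$.

A curve with slopes in $[-1,1]$ that crosses $P_a^*$ contains, for each letter $(a,n,b)$, exactly one arc whose image crosses $P_b^*$. Applying this repeatedly to horizontal segments, and using Fubini's theorem, gives $|[\mathbf w]_z|\asymp1/j_z(\mathbf w)$. The chain rule finishes the proof. ∎

The branches of $F$ preserve area. So Prop. 3.2 has the following consequence, first for cylinders and then for all measurable sets.

**Corollary 3.3.** *Given $z$ and given $x\in P_a^*$, the joint law of the past and future itineraries is at least $C^{-1}$ times the product of their laws.*

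### 3.2. The K property

**Proposition 3.4.** *For every choice of the $t_k$, the map $f$ is K.*

*Proof.* By the Rokhlin–Sinai theorem [16], a $\sigma$-algebra $\mathcal F$ with $f^{-1}\mathcal F\subset\mathcal F$, whose iterates generate, contains the Pinsker algebra. This applies to the algebra generated by $z$ and the present and future rectangles. For $f^{-1}$ it applies to the algebra generated by $z$ and the present and past rectangles. By Cor. 3.3, a Pinsker-measurable function $\phi$ is therefore a function $\phi_a(z)$ on $P_a^*\times\mathbb T$.

The same holds for $\phi\circ f^n$. So if two words start at $a$, have the same total height, end at $b$ and $b'$, and have labels $J$ and $J'$, then
$$\phi_b(z+J\alpha)=\phi_{b'}(z+J'\alpha)\quad\text{for a.e. }z.$$
Trading a step spent at $e_0$ for a step spent at $e_3$ changes the label by one. Hence each $\phi_b$ is invariant under rotation by $\alpha$, and is constant. The constants agree because the transition matrix is primitive.

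Thus every $\phi\circ f^n$ is constant on $Y$. These constants agree because $\mu(Y\cap f^{-1}Y)>0$. Since the iterates of $Y$ cover $M$, the function $\phi$ is constant. ∎

### 3.3. A uniform ergodic theorem

**Proposition 3.5.** *There is $J_0$ with the following property. Let $\psi\in L^2(Y)$ be a real function of $z$ and the first letter, and suppose that*
$$\int_{Y_0}\psi(x,z)\,dx=G(z+\alpha)-G(z),\qquad G\in L^2(\mathbb T).$$
*Suppose that $\psi$ and $G$ vanish for $z$ outside a set $I$. Let $F'$ be the first return map to $Y_0\times\bigcup_{|j|\le J_0}(I+j\alpha)$. Then for each $\delta\in(0,\frac12)$ there is $n\le\exp(C\delta^{-3})$ such that*
$$\Big\|\frac1n\sum_{i<n}\psi\circ F'^i\Big\|_2\le C\sqrt\delta\,(\|\psi\|_2+\|G\|_2).$$

*Proof.* Assume $\|\psi\|_2+\|G\|_2=1$. By the pigeonhole principle, there is $n\in[1/\delta,\exp(C\delta^{-3})]$ such that the spectral measure of $\psi$ gives mass at most $\delta^2$ to $\{\delta/n<|\theta|\le1/(\delta n)\}$.

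Let $X$ be the average in the statement, and let $X^-=X\circ F'^{-n}$. Both are within $C\delta$ of the spectral projection of $\psi$ to $\{|\theta|\le\delta/n\}$. Hence
$$\|X-X^-\|_2\le C\delta,\qquad \|X\|_2^2\le\langle\psi,X\rangle+C\delta .$$

Given $z$, the function $X$ depends on the future and $X^-$ on the past. By Cor. 3.3, $X$ is within $C\delta$ of its conditional mean $X_a(z)$ given $a$ and $z$. Also $\|X\circ F'-X\|_2\le2\delta$. A letter from $a$ to $b$ of height at most two has area bounded below. So for such a letter, $X_a(z)$ and $X_b(z+\alpha c_Y)$ are $C\delta$-close in $L^2$ where both are defined.

These letters, traversed in either direction, form a connected graph. It has a closed path of label $\pm1$, obtained by comparing heights one and two at the point where $c(a,a)=\pm1$. Fix a vertex $a_0$. Choose paths of label $0$ from $a_0$ to every $a$, and a closed path of label $-1$ at $a_0$. Let $J_0$ bound their partial labels. Then $X_a(z)$ and $X_{a_0}(z-\alpha)$ are $C\delta$-close to $X_{a_0}(z)$ in $L^2(I)$. Consequently
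$$\langle\psi,X\rangle=\int G(z)\big(X_{a_0}(z-\alpha)-X_{a_0}(z)\big)\,dz+O(\delta)=O(\delta).\qquad∎$$

## 4. Establishing the speeds of the clocks

This section proves Prop. 4.1 below. In Sec. 4.1 we discard some long columns. In Sec. 4.2 we sum the areas of the layers along the rotation, and in Sec. 4.3 we compare that sum with the elapsed time.

Write $J_n=\sum_{i<n}c\circ f^i$, so that clock $k$ advances by $J_n\theta_k$ in time $n$. Put $\bar c=\max|c|$. For a function $\phi$ on $\mathbb T$, let $S_J\phi(z)=\sum_{0\le j<J}\phi(z+j\alpha)$, extended to negative $J$ as a cocycle.

Let $\Gamma(z)=\int\rho(x,z)\,dx$ be the area of a layer, and let $\Gamma_i$ be the part contributed by $\Omega_i$. The function $\Gamma_i$ has period $\frac12$ and is supported on $I_i$. At $z=1/i+s_i\varepsilon_iy'$ with $|y'|\le2$, it equals
$$\frac{C_1s_i^2}{\varepsilon_i}\int_0^{2-|y'|}\big(1+\chi(u)\Xi_i'(y')\big)u\,du=\frac{C_1s_i^2}{\varepsilon_i}\Big(\frac{(2-|y'|)^2}2+C_2\Xi_i'(y')\Big),\tag{4.1}$$
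with fixed constants $C_1,C_2>0$. Put $\gamma_k=2C_1C_2k^{-22}\int\chi$, and define
$$B_k(\tau)=1-\sum_{i>k}\mu(\Omega_i)+t_k\gamma_k\tau,\qquad \omega_k(\tau)=\frac{\theta_k\Phi}{B_k(\tau)} .$$
These numbers depend on no parameter other than $t_k$. For large $k$, the speeds $\omega_k(\tau)$ of distinct types differ by at least $1/n_k$.

A point is **$k$-regular** if:

- **(R1)** $d_{k+1}$ and $d_{k+2}$ are constant along its trajectory for $|n|\le2n_k$;
- **(R2)** $|J_n\theta_k-n\,\omega_k(\tau_k)|\le k^{-6}$ for all but $k^{-2}n_k$ of the times $0\le n<2n_k$.

**Proposition 4.1 (Speeds).** *The points that are not $k$-regular have measure at most $Ck^{-2}$.*

In the proof, $k$ is large and $\delta_*=k^{-100}$. The layers in $\bigcup_{i>k}I_i$ are called **deep**. Their total volume is at most $Ck^{-8}$.

### 4.1. Discarding long columns

By Lem. 2.1(4), there is a moderate $K_1$ such that $w,|\xi_i|\ge1/K_1$ in all the traps, outside $\bigcup\Omega_i$ and a set of volume $C\delta_*$. In particular, the layers in $\bigcup_i\big(\{|z-1/i|<s_i/K_1\}\setminus I_i\big)$ and their translates by $\frac12$ have volume at most $C\delta_*$. By Lem. 2.1(2), we have $\rho\le C\rho_0/\varepsilon_i$ on layers in $I_i$, and $\rho\le CK_1\rho_0$ on all the remaining layers.

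Let $H_0$ be the height function for $\rho_0$. On a layer where $\rho\le K'\rho_0$ with $K'\geq1$, we have $H\le2K'H_0$. Also $H_0\le Cv^{-2}$ in a neutral rectangle. Splitting at $r=v^{1/4}$ shows that $\{x_1x_2<v\}$ has $\rho_0$-area at most $C\exp(-\sqrt{\log(1/v)})$. Therefore
$$\int_{H_0>K}H_0\,dx\le C\exp\big(-C^{-1}\sqrt{\log K}\big).$$

Let $\mathcal G_0$ be the union of the columns of height at most $K$. For $k_0\le i\le k$, let $\mathcal G_i$ be the union of the columns at $p$ with $z\in I_i$ and $K<H\le K/\varepsilon_i$. By the estimates above, we can choose a moderate $K$ with the following property:

$$\text{Apart from columns at $p$ in deep layers, the complement of }\textstyle\bigcup_i\mathcal G_i\text{ has volume at most }C\delta_*.\tag{4.2}$$

### 4.2. Sums along the rotation

Define
$$\Gamma^\flat(z)=\int_{(x,z)\notin\bigcup\Omega_i}\min(\rho,K_1\rho_0)\,dx,\qquad \tilde\Gamma=\Gamma^\flat+\sum_{i\le k}\Gamma_i .$$
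Off the deep layers, $\tilde\Gamma$ is within $C\delta_*$ of $\Gamma$ in $L^1$. For fixed $x$, each trap that is met contributes at most $CK_1^2\rho_0(x)$ to the variation in $z$ of the integrand. So $\operatorname{Var}\Gamma^\flat\le CK_1^2\sum s_i^2$, which is moderate.

Call $z$ **central** if $q_{k+1}z$ and $q_{k+2}z$ are at relative distance at least $4e^{-k}$ from the ends of their cells. For $|j|\le2\bar cn_k$, replacing $z$ by $z+j\alpha$ moves these two clocks negligibly. So central points satisfy (R1).

**Lemma 4.2.** *We have $S_{q_{k+1}}\tilde\Gamma\le Cq_{k+1}$ everywhere. If $z$ is central and $|J|\le2\bar cn_k$, then*
$$|S_J\tilde\Gamma(z)-JB_k(\tau_k(z))|\le Ck^{-9}q_{k+1}.$$

*Proof.* We use the Denjoy–Koksma inequality $|S_{q_j}\phi-q_j\int\phi|\le\operatorname{Var}\phi$ [7]. By (2.2) and (4.1), $\operatorname{Var}\Gamma_i\le Ce^{4i}q_{i+2}$.

For the nonnegative function $\Gamma^\flat+\sum_{i\le k-3}\Gamma_i$, use blocks of length $q_k$. Its average over a full block differs negligibly from its integral. An incomplete block contributes $O(q_k)$.

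For $\Gamma_{k-2}$, $\Gamma_{k-1}$ and $\Gamma_k$, use blocks of length $q_{k+1}$. Since $\Gamma_i\le Cs_i^2\varepsilon_i^{-1}1_{I_i}$, any block, full or not, contributes $O(k^{-9}q_{k+1})$. This proves the first assertion. For central $z$, the averages over full blocks are as follows, up to negligible errors.

- For $\Gamma_{k-2}$ the average is $\mu(\Omega_{k-2})$, by the bound on its variation.
- For $\Gamma_{k-1}$, use (2.2) and freeze the second argument of $W_{k-1}$. This does not change its values along the block. The resulting function has variation at most $Ce^{2k}q_k$. Since $W_{k-1}$ has mean zero in its first argument, the average is $\mu(\Omega_{k-1})$.
- For $\Gamma_k$, the factor $W_k$ equals $k^{-13}\tau_k(z)$ throughout. The average is $\mu(\Omega_k)+t_k\gamma_k\tau_k(z)$.

Finally, $\int\tilde\Gamma=1-\sum_{i>k}\mu(\Omega_i)+O(\delta_*)$. Adding the contributions proves the lemma. ∎

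### 4.3. Elapsed time

*Proof of Prop. 4.1.* Put $\Gamma_i^*(z)=\int_{Y_0}H1_{\mathcal G_i}\,dx$. Kac's formula for $g_z$ gives $\int_{Y_0}H\,dx=\Gamma(z)$. On the deep layers, which have negligible length, both $\tilde\Gamma$ and $\sum\Gamma_i^*$ are moderate. So (4.2) gives
$$\Big\|\tilde\Gamma-\sum_i\Gamma_i^*\Big\|_1\le C\delta_*.$$

Let $\mathcal L$ be the union of $\mathcal G_0$ and all columns at $p$. The area $A_j$ of $\{x\in Y_0:(x,z)\in\mathcal L,\ c_Y=j\}$ does not depend on $z$. Away from $p$ this is because the branches do not depend on $z$. At $p$ it is because the label depends only on the rectangle of exit, and the set of exit points is fixed. Put $\Phi_*=\sum jA_j=\Phi+O(\delta_*)$, and define functions on $M$ by
$$\psi_i(x,z)=1_{\mathcal L}\,S_{c(x)}\Gamma_i^*(z)-\Phi_*1_{\mathcal G_i}.$$

The sum of $\psi_i$ over a column depends only on $z$ and the letter. Its integral over $Y_0$ is
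$$\sum_jA_j\,(S_j\Gamma_i^*-j\Gamma_i^*).$$
This has the form $G(z+\alpha)-G(z)$, because $\phi(z+l\alpha)-\phi(z)=S_l\phi(z+\alpha)-S_l\phi(z)$.

Set $I_0=\mathbb T$ and $\varepsilon_0=1$. The function $G$ and all partial sums of $\psi_i$ in a column are at most a moderate multiple of $1/\varepsilon_i$. They are supported over a moderate number of translates of $I_i$.

Apply Prop. 3.5 to the column sum. By the Cauchy–Schwarz inequality, the resulting average has $L^1$ norm at most a moderate multiple of $\sqrt\delta$. We make this smaller than $\delta_*/k$, with $1/\delta$ moderate. In a Birkhoff sum, replacing the column sums by these averages changes only terms at the two ends. The total change is at most $e^{m_k}/\varepsilon_k$ for some moderate $m_k$, which is a negligible multiple of $q_{k+1}$. Hence, for $n\le2n_k$,
$$\Big\|\sum_{j<n}\sum_i\psi_i\circ f^j\Big\|_{L^1(\mu)}\le C\delta_*n_k .$$

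Since $c$ vanishes where $\rho\neq\rho_0$, we have $\|S_c\phi\|_{L^1(\mu)}\le\bar c\|\phi\|_1$. So, off the deep layers, $S_c\tilde\Gamma-\Phi$ is within $C\delta_*$ of $\sum\psi_i$ in $L^1(\mu)$. Let $\mathcal D$ be the set of $z$ such that $z+j\alpha$ is deep for some $|j|\le2\bar cn_k$. We obtain
$$\int_{z\notin\mathcal D}|S_{J_n}\tilde\Gamma(z)-n\Phi|\,d\mu\le Ck^{-40}q_{k+1}\qquad(n\le2n_k).\tag{4.3}$$

By Lem. 4.2, $\int_{\mathcal D}\tilde\Gamma\le Cn_k\varepsilon_{k+1}$, which is negligible. The non-central values of $z$ have relative length at most $Ce^{-k}$ in $\mathbb T$ and in each $I_i$ with $i\le k$. So the integral of $\tilde\Gamma$ over them is at most $CK_1e^{-k}$. Thus $z$ is central and lies outside $\mathcal D$, except on a set of volume $Ck^{-8}$.

By (4.3) and Markov's inequality, outside a further set of volume $Ck^{-2}$ the integrand in (4.3) exceeds $k^{-7}q_{k+1}$ for at most $k^{-2}n_k$ times $n$. At all other times, Lem. 4.2 gives $|J_nB_k(\tau_k)-n\Phi|\le2k^{-7}q_{k+1}$. Multiplying by $|\theta_k|/B_k(\tau_k)$ gives (R2). ∎

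By (R1) and the Borel–Cantelli lemma, almost every point satisfies
$$d_k\circ f=d_k\quad\text{for all large }k.\tag{4.4}$$
On the other hand, $d_k\circ\iota=d_k+k^6$ for every $k$, since $q_k$ is odd.

## 5. Rigidity and its consequences

After a counting lemma in Sec. 5.1, we prove the rigidity of the clocks in Sec. 5.2. We deduce Thms. 1.3 and 1.1 in Sec. 5.3, and Thm. 1.2 in Sec. 5.4.

### 5.1. Heavy frequencies

Put $\beta=k^{-6}$. Consider a sequence $U(n)\in\mathbb T$ indexed by an interval of at most $3\bar cn_k$ integers. A number $\omega\in[-\beta,\beta]$ is **$\delta$-heavy** for $U$ if some arc of length $20\beta$ contains $U(n)-n\omega$ for at least $\delta n_k$ indices.

**Lemma 5.1.** *Let $k$ be large.*

1. *If $1/n_k\le|\omega|\le2\beta$, an arc of length $40\beta$ contains $n\omega$ for at most $C\beta n_k$ indices.*
2. *If $k^{-2}\le\delta\le1$, a $1/n_k$-separated set of $\delta$-heavy numbers has at most $C/\delta$ elements.*

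*Proof.* The sequence $n\omega$ passes the arc at most $Cn_k|\omega|$ times, and each passage takes at most $C\beta/|\omega|$ steps. This is (1).

By (1), the index sets of two separated heavy numbers share at most $C\beta n_k$ elements. If there are $m$ such numbers, inclusion–exclusion gives $m\delta-Cm^2\beta\le3\bar c$. This fails for $m=\lceil4\bar c/\delta\rceil$. ∎

### 5.2. Rigidity of the clocks

An automorphism $h$ of a space $(X,\nu)$ is **nearly periodic** if there are finite partitions $\mathcal Q_i$ increasing to the full $\sigma$-algebra, integers $k_i\to\infty$, and positive integers $u_i\le\sqrt{k_i}$ with the following property. With probability tending to one, the $\mathcal Q_i$-itinerary of a point has period $u_i$ during the times $[0,2n_{k_i}]$. Permutations of finite sets are nearly periodic, and so are Cartesian powers of a nearly periodic automorphism.

We choose the parameters $t_k$ independently and uniformly in $[\frac12,1]$.

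**Proposition 5.2 (Rigidity).** *Let $h$ be nearly periodic. The following holds for almost every $(t_k)$. If $(\Psi_y)_{y\in X}$ is a measurable family of automorphisms of $(M,\mu)$ with*
$$\Psi_{hy}\circ f=f\circ\Psi_y,$$
*then there are $e\in\{0,1\}$ and an $h$-invariant set of $y$ of positive measure for which, at almost every point of $M$,*
$$d_k\circ\Psi_y=d_k\circ\iota^e\quad\text{for all large }k.$$

*Proof.* We work on $X\times M$, with the map $T=h\times f$ and the probability $\mathbb P=\nu\times\mu$. Let $d_k'$ and $\tau_k'$ denote the readings and types of the image under $\Psi_y$. We identify a reading $d$ of clock $k$ with the point $d/2k^6$ of $\mathbb T$.

**Step 1. Agreement propagates to slower clocks.** Let $E_k^e$ be the event that $d_j'=d_j\circ\iota^e$ for $j=k$ and $j=k+1$. By the definition of types,
$$\{\tau_k'=\tau_k\}=E^0_{k+1}\cup E^1_{k+1},\qquad E_k^e\cap\{\tau_k'=\tau_k\}\subset E^e_{k+1}.$$

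Suppose a point and its image are $k$-regular and have different types. By (R2) and Lem. 5.1(1), the event $E_k^e$ occurs at no more than $Ck^{-2}n_k$ of the first $n_k$ times. By (R1), Prop. 4.1 and stationarity,
$$\mathbb P(E_k^e\setminus E_{k+1}^e)\le Ck^{-2}.$$
So $E_k^e$ converges almost surely to an event $E^e$. This event is $T$-invariant by (4.4). It depends only on $y$, since $f$ is weakly mixing. It therefore suffices to prove
$$\limsup_{k\to\infty}\mathbb P(\tau_k'=\tau_k)>0.\tag{5.1}$$

**Step 2. One finite code predicts all the readings.** Let $\eta>0$ be small, and choose $l$ so large that the errors $Ck^{-2}$ below have sum less than $\eta$ over $k\ge l$. By Prop. 3.2, we can approximate $(d_l',d_{l+1}')$, with probability of error less than $\eta$, by a **code** $(\hat d_l,\hat d_{l+1})$. By this we mean a function of an atom of some $\mathcal Q_i$, finitely many binary digits of $z$, and the rectangles visited at times $|n|\le l'$. There are countably many codes, and their descriptions do not involve the parameters.

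Given $\hat d_k$ and $\hat d_{k+1}$, we define $\hat d_{k+2}$. Say that a type $\tau$ is **supported** at a point if
$$\operatorname{dist}\big(\hat d_k\circ T^n,\ \hat d_k+n\omega_k(\tau)\big)\le3\beta$$
for at least $k^{-2}n_k$ times $n\in[0,n_k)$. If exactly one type is supported, and it is compatible with $\hat d_{k+1}$, the two together determine a reading $\hat d_{k+2}$. Otherwise put $\hat d_{k+2}=0$.

We estimate the new error. Suppose the image point is $k$-regular. Let $G$ be the set of times in $[0,n_k)$ at which $\hat d_k$ is correct and the inequality in (R2) holds for the image. The true type is supported at every time in $G$, except possibly the last $k^{-2}n_k$ of them.

If a type $\tau$ is supported at some time in $[0,n_k)$, then $\omega_k(\tau)$ is $k^{-2}$-heavy for $(\hat d_k\circ T^n)_{0\le n<2n_k}$. By Lem. 5.1(2) there are at most $Ck^2$ such types. Fix one, and consider the phases $\hat d_k\circ T^n-n\omega_k(\tau)$. Each phase at a supporting time has at least $k^{-2}n_k$ phases within $3\beta$ of it. So the phases at supporting times lie in at most $2k^2$ arcs of length $12\beta$. If $\tau$ is not the true type, Lem. 5.1(1) shows that each arc accounts for at most $C\beta n_k$ times in $G$.

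Thus the true type is the only supported one at all but $C(k^{-2}+k^4\beta)n_k$ times in $G$. By stationarity, the probability of error increases by at most $Ck^{-2}$ at this step. Hence
$$\mathbb P(\hat d_k\ne d_k')\le2\eta\qquad\text{for all }k\ge l.$$
The rule defining $\hat d_k$ involves only the parameters $t_i$ with $i\le k-2$. For large $k$, it uses only $z$ and the itineraries during the times $[-l',q_k]$.

**Step 3. The predicted reading is nearly a function of the layer.** Fix a non-neutral rectangle $P_a$. Given $y$ and $z$, the function $\hat d_k\circ T^{l'}$ depends on the future, and $\hat d_k\circ T^{-q_k}$ depends on the past. By (R1) at level $k-1$, each equals $d_k'$ with probability at least $1-3\eta$ for large $k$.

Let $\phi_k(y,z)$ be the most likely value of $\hat d_k\circ T^{l'}$ given $y$, $z$ and $x\in P_a$, with ties broken in a fixed way. By Cor. 3.3,
$$\mathbb P\big(x\in P_a,\ d_k'\ne\phi_k(y,z)\big)\le C\eta.\tag{5.2}$$
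Redefine $\phi_k(y,z)=0$ if $z+j\alpha\in I_k$ for some $|j|\le2\bar cq_k$. These $z$ have length at most $Cq_k\varepsilon_k\to0$, so (5.2) still holds for large $k$. Now $\phi_k$ does not depend on $t_k$, because that parameter affects only the layers in $I_k$.

**Step 4. Excluding parameters.** For types $\tau\ne\tau'$, put
$$\omega_*(\tau,\tau')=\theta_kB_k(\tau)/B_k(\tau').$$
Its derivative with respect to $t_k$ has absolute value at least $C^{-1}k^{-22}/q_{k+1}$.

Call $(y,z)$ **resonant** if one of these $O(k^{24})$ numbers is $k^{-1}$-heavy for the sequence $\phi_k(y,z+J\alpha)$, $|J|\le\bar cn_k$. By Lem. 5.1(2), the heavy numbers lie in at most $Ck$ intervals of length $2/n_k$. By Step 3, they do not depend on $t_k$. So, with the other parameters fixed, a given $(y,z)$ is resonant for a set of $t_k$ of measure at most
$$Ck^{24}\cdot k\cdot k^{-60}\cdot k^{22}=Ck^{-13}.$$
These bounds are summable. By Fubini's theorem, almost every $(t_k)$ has the following property: for every code, the $(\nu\times dz)$-measure of the resonant set tends to zero. This property does not mention $\Psi$, and it is our only requirement on the parameters.

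**Step 5. The types agree with positive probability.** Since $J_n/n\to\Phi\ne0$ almost everywhere, we can fix $n_*$ so that $J_n\ne0$ for all $n>n_*$, outside a set of measure $\eta$. Let $\mathcal E_k$ be the event that this holds, that $x\in P_a$, and that $d_k'=\phi_k(y,z)$. Put $m=|P_a|/4$. For small $\eta$, (5.2) gives $\mathbb P(\mathcal E_k)\ge3m$.

Take $k=k_i$ and $u=u_i$ with $i$ large, and put $N=\lfloor n_k/u\rfloor$. Consider the points of $\mathcal E_k$ that visit $\mathcal E_k$ fewer than $mN$ times during their first $N$ iterates under $T^u$. They have measure at most $m$, since any $N$ consecutive iterates contain at most $mN$ such points. So with probability at least $m$, all of the following hold:

- the point and its image are $k$-regular, and $(y,z)$ is not resonant;
- the $\mathcal Q_i$-itinerary of $y$ has period $u$ during $[0,2n_k]$;
- the trajectory is in $\mathcal E_k$ at $mN$ or more times $n<n_k$ divisible by $u$.

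At these times, $d_k'\circ T^n=\phi_k(y,z+J_n\alpha)$. Discard the at most $2k^{-2}n_k$ times excluded in (R2) for the point or its image. At the remaining times, $d_k'\circ T^n$ is within $2\beta$ of a constant plus $n\omega_k(\tau_k')$, and $n\omega_k(\tau_k)$ is within $\beta$ of $J_n\theta_k$. So the values
$$\phi_k(y,z+J_n\alpha)-J_n\,\theta_kB_k(\tau_k)/B_k(\tau_k')$$
lie in one arc of length $20\beta$.

Each value of $J_n$ occurs at no more than $n_*+1$ of these times. Since $u\le\sqrt k$, at least $n_k/k$ distinct values occur when $k$ is large. As $(y,z)$ is not resonant, we must have $\tau_k=\tau_k'$. This proves (5.1). ∎

### 5.3. Square roots and the three-dimensional example

*Proof of Thm. 1.3.* The manifold $M$ is diffeomorphic to $\mathbb T^3$. By Prop. 3.4, $f^2=(\iota f)^2$ is K, and hence so is $\iota f$.

Choose the parameters as in Prop. 5.2 for the exchange of two points. If an automorphism $\Psi$ commutes with $f^2$, we may apply that proposition to $\Psi_0=\Psi$ and $\Psi_1=f\Psi f^{-1}$. So there is $e\in\{0,1\}$ such that, almost everywhere,
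$$d_k\circ\Psi=d_k+ek^6\quad\text{for all large }k.$$

If $\Psi^2=\iota f$, then $\Psi$ commutes with $f^2=\Psi^4$. Hence $d_k\circ\Psi^2=d_k$ for large $k$. But $d_k\circ\iota f=d_k+k^6$ for large $k$ by (4.4), a contradiction.

If $\Psi f=\iota f\Psi$, then again $\Psi$ commutes with $f^2$. Applying $d_k$ to both sides gives $ek^6\equiv(e+1)k^6\pmod{2k^6}$, another contradiction. ∎

*Proof of Thm. 1.1.* We make Ornstein's two-level tower [13] smooth. Replace $p\in\Sigma$ by a boundary circle, with collar coordinate $R^2/2$. The volume $\mu$ is smooth and positive up to the resulting boundary torus, and $f$ is infinitely tangent to the identity there. Glue two copies of this manifold along the boundary. The result is the product of a closed surface of genus two and a circle.

Let $\varrho$ be the translation of $Z$ by $\frac14$. On the two copies define
$$G(\mathbf x,0)=(\varrho\mathbf x,1),\qquad G(\mathbf x,1)=(f\varrho\mathbf x,0).$$
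Both $\varrho$ and $f\varrho$ are infinitely tangent to $\varrho$ along the boundary. So $G$ is a $C^\infty$ volume-preserving diffeomorphism. Its square on the first copy is the K-automorphism $\iota f$. Hence $G$ is ergodic, and its Pinsker algebra is the partition into the two copies.

If $G$ split, it would be the product of the exchange of two points and a K-automorphism $K$. Then $\iota f$ would be isomorphic to $K^2$, contrary to Thm. 1.3. ∎

### 5.4. A weakly mixing example

*Proof of Thm. 1.2.* Consider the $C^\infty$ closure of the set of area-preserving conjugates of horizontal translations of $\mathbb T^2$. Weakly mixing maps are residual in this space [2, 4], and periodic maps are dense in it.

Let $\mathcal Q_i$ be the dyadic partitions of $\mathbb T^2$. Consider the condition that, for some $k\ge i$ and $u\le\sqrt k$, the $\mathcal Q_i$-itinerary has period $u$ during $[0,2n_k]$ with probability greater than $1-1/i$. This condition is open, and every periodic map satisfies it. By Baire's theorem there is a weakly mixing, nearly periodic diffeomorphism $h_0$. The powers $h_0^{u_i}$ converge weakly to the identity, so $h_0$ has zero entropy.

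Let $h=h_0\times h_0$ on $N=\mathbb T^4$, and let $j$ exchange the two factors. Choose the parameters of $f$ as in Prop. 5.2 for $h\times h$. The involution $j\times\iota$ has no fixed points. So $h\times f$ descends to a weakly mixing volume-preserving diffeomorphism of the closed seven-manifold $(N\times M)/(j\times\iota)$.

Suppose that this quotient splits, with K factor $K$. Lift both factors to $N\times M$. The Pinsker algebra of a product is the product of the Pinsker algebras, and a K factor is independent of the Pinsker algebra [16]. So the factor of zero entropy is measurable with respect to $N$, and $K$ is independent of $N$. Together, $N$ and $K$ generate all $(j\times\iota)$-invariant sets and a fundamental domain of $j$. They therefore generate everything.

It follows that there is a measurable family of isomorphisms $\pi_y$, $y\in N$, from the space of $K$ to $(M,\mu)$ such that
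$$\pi_{hy}\circ K=f\circ\pi_y,\qquad \pi_{jy}=\iota\circ\pi_y .$$

Write $y\sim y'$ if, almost everywhere, $d_k\circ\pi_y=d_k\circ\pi_{y'}$ for all large $k$. This is an equivalence relation, and $h$ preserves it by (4.4). Apply Prop. 5.2 to $\Psi_{(y,y')}=\pi_{y'}\pi_y^{-1}$. For a set of pairs of positive measure, either $y\sim y'$ or $jy\sim y'$. So some equivalence class has positive measure.

A power of $h$ preserves this class. Since $h$ is weakly mixing, the class has full measure. Hence $y\sim jy$ for almost every $y$. This is impossible, because $d_k\circ\pi_{jy}=d_k\circ\pi_y+k^6$ for every $k$. ∎
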